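# Quartic Tensor Field Theories in the Entire Subcritical Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness for the Langevin dynamic of quartic tensor field theories of rank $d\geq3$ throughout the subcritical regime, at every coupling and mass. This confirms a conjecture of Chandra and Ferdinand, who obtained local solutions for the $\mathrm T^4_3$ and $\mathrm T^4_4$ models. Non-melonic interactions are allowed. The dynamic comes down from infinity at the optimal rate and mixes exponentially fast, uniformly in the cut-off and in the initial condition. The cut-off measures converge to a non-Gaussian limit, and we find the exact threshold at which this limit becomes singular with respect to the free field. In particular, the $\mathrm T^4_4$ measure is singular.

## 1 Introduction

Stochastic quantization constructs a Euclidean field theory as the equilibrium of its Langevin dynamic. For $\Phi^4_2$ this dynamic was solved by Da Prato and Debussche [DPD03], who subtracted an explicit rough process and showed that the remainder obeys a classically well-posed equation. For $\Phi^4_3$ such a shift is no longer enough, and one turns to regularity structures or paracontrolled calculus [Hai14, GIP15]. Global bounds are known in both cases, and indeed in every dimension below the critical one [TW18, MW17, CMW23].

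Tensor field theories replace the local quartic interaction by a non-local one. We show that for these models a finite shift suffices arbitrarily close to criticality, and that it controls the dynamic for all times.

### 1.1 Tensor field theories

Fix $d\ge3$, let $[d]=\{1,\dots,d\}$, and give $\mathbb T=\mathbb R/2\pi\mathbb Z$ its normalized measure. Let $e_0=1$, $e_\ell=\sqrt2\cos(\ell\,\cdot)$ and $e_{-\ell}=\sqrt2\sin(\ell\,\cdot)$ for $\ell\ge1$. Using the product basis $(e_m)_{m\in\mathbb Z^d}$, we identify a real distribution on $\mathbb T^d$ with a real array $(\phi_m)$. For $I\subset[d]$ this array is a matrix indexed by $\mathbb Z^I\times\mathbb Z^{I^c}$, whose Schatten 4-norm we denote by $\|\phi\|_{M^4_I}$.

The connected quartic tensor invariants are indexed by ordered partitions $\pi=(I_1,I_2,I_3)$ of $[d]$ into possibly empty blocks, none equal to $[d]$. They are
$$\mathcal T_\pi(f_1,f_2,f_3,f_4)=\sum f_1(x,y,z)f_2(x,y',z')f_3(x',y,z')f_4(x',y',z),\tag{1.1}$$
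with $x,x'\in\mathbb Z^{I_1}$, $y,y'\in\mathbb Z^{I_2}$ and $z,z'\in\mathbb Z^{I_3}$. We call $\pi$ *melonic* if its blocks have sizes $0,1,d-1$ in some order.

Choose real couplings $\lambda_\pi$ that do not depend on the order of the blocks. Then $\mathcal T=\sum_\pi\lambda_\pi\mathcal T_\pi$ is symmetric, and we set
$$V(\phi)=\tfrac14\mathcal T(\phi,\phi,\phi,\phi),\qquad(\mathcal N(f_1,f_2,f_3),f_4)=\mathcal T(f_1,f_2,f_3,f_4),\qquad\mathcal N(\phi)=\mathcal N(\phi,\phi,\phi).$$
Let $\|\phi\|_M$ be the maximum of $\|\phi\|_{M^4_I}$ over the non-empty blocks $I$ of those $\pi$ with $\lambda_\pi\ne0$. We assume that
$$\lambda_\pi\neq0\text{ for some melonic }\pi,\qquad V(\phi)\gtrsim\|\phi\|_M^4.\tag{1.2}$$
This holds for every positive combination of the $\|\phi\|^4_{M^4_I}$, $\emptyset\ne I\subsetneq[d]$, that includes a singleton. By (A.1) below, any other invariant may be added with either sign, provided these positive terms are large enough.

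The kinetic operator is the Fourier multiplier
$$L(m)=\Big(1+\sum_{c\in[d]}|m_c|^\theta\Big)^{2s/\theta},\qquad\theta\ge\frac{d-1}2.\tag{1.3}$$
The melonic one-loop correction to the coupling is $\sum_{x\in\mathbb Z^{d-1}}L(x,0)^{-2}$. It is finite exactly in the *subcritical regime*
$$s>\frac{d-1}4.\tag{1.4}$$
In this regime (1.3) includes $(1-\Delta)^s$ for $d\in\{3,4,5\}$, and $1+\sum_c(-\partial_c^2)^s$ in every rank. The $\mathrm T^4_d$ model is the case $L=1-\Delta$, $V=\frac\lambda4\sum_c\|\phi\|^4_{M^4_{\{c\}}}$.

Let $\Pi_N$ project onto $|m|_\infty\le N$. Let $\mathfrak g$ and $\mathfrak g_N$ be the centred Gaussian measures with covariances $L^{-1}$ and $\Pi_NL^{-1}$. The regularized measures are
$$\mathrm d\nu_N(\phi)\propto\exp\Big(-V(\phi)+\frac{a_N}2\|\phi\|_{L^2}^2\Big)\mathrm d\mathfrak g_N(\phi).\tag{1.5}$$

The $\mathrm T^4_3$ and $\mathrm T^4_4$ models were constructed at small coupling, together with Borel summability, in [DR16, RV19]. The work closest to ours is that of Chandra and Ferdinand [CF23]. For these two models they proved convergence of local in time solutions started near equilibrium, an $L^2$ bound of order $t^{-3/2}$ before the blow-up time, and tightness of $(\nu_N)$. They left open global existence and the construction of a Markov process, and they expected $\mathrm T^4_4$ to be singular with respect to $\mathfrak g$. They also conjectured that, once the dimension is made continuous, for instance by fractional Laplacians, longer and longer Da Prato–Debussche expansions give local well-posedness in the whole subcritical regime. Global solutions of a related matrix model, the two-dimensional Moyal model, were later obtained in [SWW25].

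### 1.2 Main results

We assume (1.2)–(1.4) throughout, and fix $\gamma>\max(\frac d2-s,\frac14)$.

#### 1.2.1 Langevin dynamic

Let $\xi$ be a white noise on $\mathbb R\times\mathbb T^d$. By (1.1), $\mathcal N$ preserves $\Pi_NL^2$. On this space, $\nu_N$ is invariant for
$$\partial_t\phi=-L\phi-\mathcal N(\phi)+a_N\phi+\sqrt2\,\Pi_N\xi.\tag{1.6}$$
We write $\phi_N^x$ for the solution started from $\Pi_Nx$.

Our initial data are arbitrary $L^2$ perturbations of *admissible* sequences (Definition 2.1). These sequences include zero, the cut-off free field, and the rough part of the data used in [CF23].

**Theorem 1.1.** *There are constants $\mathfrak C_N$ such that the following hold for every $a\in\mathbb R$, with $a_N=\mathfrak C_N+a$.*

*(i) Let $(F_N)$ be admissible, with limit $F$. Almost surely, for every sequence $z_N\in\Pi_NL^2$ converging in $L^2$ to some $z$, the solutions of (1.6) started from $F_N+z_N$ converge in $C([0,T],H^{-\gamma})$ for all $T<\infty$. The solutions $\phi_N^{F+z}$ converge to the same limit.*

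*(ii) There are random variables $R_N$, with all moments bounded uniformly in $N$, such that*
$$\sup_{x,y}\|\phi^x_N(t)-\phi_N^y(t)\|_{L^2}\le R_N\,t^{-\frac12-\frac1{4s}},\qquad0<t\le1.$$
*The exponent is optimal. For $\mathrm T^4_3$ and $\mathrm T^4_4$ the rate is $t^{-3/4}$.*

The proof has the conjectured form. We write $\phi=\chi+v$, where $\chi$ is obtained by finitely many Picard iterations and $v$ solves an equation that is well posed in the energy space.

#### 1.2.2 The invariant measure

**Theorem 1.2.** *Let $a_N$ be as in Theorem 1.1.*

*(i) There are $C,\delta>0$, independent of $N$ and $x$, such that*
$$d_{\rm TV}\big(\mathrm{Law}\,\phi_N^x(t),\nu_N\big)\le Ce^{-\delta t}.\tag{1.7}$$

*(ii) The whole sequence $\nu_N$ converges weakly on $H^{-\gamma}$. Its limit $\nu$ is not Gaussian, and $\mathbb E_\nu\exp(\epsilon\|\phi\|_{H^{-\gamma}}^4)<\infty$ for some $\epsilon>0$.*

*(iii) Let $\mathcal S$ be the set of $x\in H^{-\gamma}$ for which $\phi^x_N$ converges almost surely in $C(\mathbb R_+,H^{-\gamma})$. Then $L^2\subset\mathcal S$ and $\mathfrak g(\mathcal S)=\nu(\mathcal S)=1$. The limits $\phi^x$ form a Markov process on $\mathcal S$. It satisfies (1.7) with $\nu$ in place of $\nu_N$, and $\nu$ is its only invariant probability measure.*

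**Theorem 1.3.** *If $s>\frac{3d-2}8$, then $\nu$ has finite relative entropy with respect to $\mathfrak g$. If $s\le\frac{3d-2}8$, then $\nu$ and $\mathfrak g$ are mutually singular. The second case includes $\mathrm T^4_4$.*

**Remark 1.4.** The length of the shift diverges as $s\downarrow\frac{d-1}4$, so we do not estimate its terms one by one. Instead we use three tools.

- The Maurey–Pisier inequality reduces all fluctuations of the Hessian of $V$ to one Gaussian estimate. This is in the spirit of the spectral gap method of [LOTT21]. The Gaussian estimate is a random tensor bound of the kind found in [HP93, DNY22].
- A Ward identity controls all expectations. Such identities are classical in matrix field theory [DGMR07].
- A real interpolation scale records a fixed gain at each Picard iteration.

**Remark 1.5.** We prove nothing for $s\le\frac{d-1}4$, and so nothing for $\mathrm T^4_5$. We also use $d<6s$, which follows from (1.4) only when $d\ge3$. For $d\geq6$ the operator $(1-\Delta)^s$ is not of the form (1.3). Near criticality its tadpole has a divergent momentum dependence, which a mass counterterm does not remove.

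### 1.3 Notation and conventions

We write $\langle m\rangle=(1+|m|^2)^{1/2}$, $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and pairing, and $H^\alpha$ for the Sobolev spaces. The letter $\rho$ runs over $1,2,4,\dots$, and $\Delta_1=\Pi_1$, $\Delta_\rho=\Pi_\rho-\Pi_{\rho/2}$. We set
$$P_t=e^{-tL},\qquad X_N(t)=\sqrt2\int_{-\infty}^tP_{t-u}\Pi_N\xi(\mathrm du),\qquad\omega=\frac{d-1}2,\qquad\zeta(t)=t^{-\omega/2s}.$$
Note that $\omega<2s$. We fix $\beta\in(\frac{d-1}4,s)$, so that
$$d-1<4\beta,\qquad d<6\beta,\qquad\omega<2\beta.\tag{1.8}$$
If $8s>3d-2$, we also require $8\beta>3d-2$. The norm of $\mathcal L(H^\beta,H^{-\beta})$ is written $\|\cdot\|_{\rm op}$.

The positive constants $C,\delta,\epsilon$ may change from line to line. Constants may depend on the model, on $a$ and $T$, on exponents and on chaos orders, but never on cut-offs. We use without comment that all $L^p(\Omega)$ norms, $1\le p<\infty$, are equivalent on Banach-valued Gaussian polynomials of bounded degree, with constants independent of the Banach space [PG99, §3.2].

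## 2 Global well-posedness of the dynamic

### 2.1 Random fields, random operators and the shift

This subsection states the stochastic estimates. They are proved in Sections 4 and 5.

A *sign flip* multiplies $\phi_m$ by $-1$ on one hyperplane $\{m_c=\ell\}$ and fixes the other entries. Let $\mathcal P_q$ be the space of finitely supported random arrays $F$, with entries in the inhomogeneous Wiener chaos of order $q$, such that $F(R\xi)=RF(\xi)$ for every sign flip $R$. For $F,G\in\mathcal P_q$ this symmetry gives $\mathbb EF=0$, and $\mathbb E[F_mG_n]=0$ when $m\ne n$.

For $c\in[d]$ and $\ell\neq0$ we define an antisymmetric operator $A=A_{c,\ell}$. If $m_c=\ell$, let $m'$ be $m$ with its $c$-th coordinate halved and rounded towards zero. Set $(Af)_m=f_{m'}$ and $(Af)_{m'}=-f_m$, and let all other entries vanish. The defect of equivariance of $F$ under the rotations $e^{uA}$ is
$$\nabla_AF=\frac{\mathrm d}{\mathrm du}\Big|_{u=0}e^{-uA}F(e^{uA}\xi).$$
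Let $D$ be the Malliavin derivative and $\mathfrak H=L^2(\mathbb R\times\mathbb T^d)$. We use two scales of norms:
$$\|F\|_{\mathcal B^\alpha}=\|F\|_{L^2(\Omega;H^\alpha)},\qquad\|F\|_{\mathcal A^\alpha}=\|DF\|_{L^2(\Omega;\mathcal L(\mathfrak H,H^\alpha))}+\sup_{c,\ell}|\ell|^{-\omega}\|\nabla_{A_{c,\ell}}F\|_{\mathcal B^\alpha}.$$
The Gaussian Poincaré inequality gives
$$\|F_m\|_{L^2(\Omega)}\le\langle m\rangle^{-\alpha}\|F\|_{\mathcal A^\alpha},\qquad\text{hence}\qquad\|F\|_{\mathcal B^{\alpha-d/2-\epsilon}}\lesssim\|F\|_{\mathcal A^\alpha}.\tag{2.1}$$

**Definition 2.1.** A sequence $F_N\in\Pi_N\mathcal P_q$, with $q$ fixed, is *admissible* if for every $\alpha<s$ there is $\epsilon>0$ such that $\|F_N-F_{N'}\|_{\mathcal A^\alpha}\lesssim N^{-\epsilon}$ for all $N'\ge N$.

**Lemma 2.2 (Random fields).** *For $\alpha\in\mathbb R$, $\sigma\ge0$ and $K\geq1$,*
$$\|\Pi_KF\|_{\mathcal A^{\alpha+\sigma}}\lesssim K^\sigma\|F\|_{\mathcal A^\alpha},\qquad\|(1-\Pi_K)F\|_{\mathcal A^{\alpha-\sigma}}\lesssim K^{-\sigma}\|F\|_{\mathcal A^\alpha},$$
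$$\|P_tF\|_{\mathcal A^{\alpha+\sigma}}\lesssim e^{-t/2}t^{-\sigma/2s}\|F\|_{\mathcal A^\alpha}.$$
*The same bounds hold in the scale $\mathcal B$. The sequence $X_N(t)$ is admissible.*

For $F,G\in\mathcal P_q$ and $I\subsetneq[d]$, define the tadpoles and their local part by
$$\tau^I_{F,G}(n)=\sum_{x\in\mathbb Z^I}\mathbb E[F(x,n)G(x,n)]\quad(n\in\mathbb Z^{I^c}),\qquad\mathfrak c(F,G)=\sum_\pi\lambda_\pi\tau^{I_1}_{F,G}(0).$$
The renormalized Hessian and product are
$$\mathcal H[F,G]=\mathcal N(F,G,\cdot)-\mathfrak c(F,G)\,\mathrm{Id},$$
$$\mathcal N^\diamond(F,G,G')=\mathcal N(F,G,G')-\mathfrak c(G,G')F-\mathfrak c(F,G')G-\mathfrak c(F,G)G'.$$
We abbreviate $\mathcal N^\diamond(F)=\mathcal N^\diamond(F,F,F)$.

Let $c(m)$ be the first index $c$ with $|m_c|=|m|_\infty$, and put $F^I_m=F_m\mathbf 1_{c(m)\in I}$. We denote by $[F]$ the maximum over $\emptyset\ne I\subsetneq[d]$ of the $\ell^2$ operator norm of the matrix $(\langle x\rangle^{-\beta}F^I(x,n))_{x\in\mathbb Z^I,n\in\mathbb Z^{I^c}}$.

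**Lemma 2.3 (Random operators).** *If $F,G,G'\in\mathcal P_q$ have $\mathcal A^\beta$ norm at most one, then $\mathcal N^\diamond(F,G,G')\in\mathcal P_{3q}$ and, for every $p<\infty$,*
$$\mathbb E\big([F]^p\big)+\mathbb E\|\mathcal H[F,G]\|_{\rm op}^p+\|\mathcal N^\diamond(F,G,G')\|_{\mathcal A^{-\beta}}\lesssim1.$$

**Proposition 2.4 (The shift).** *There are constants $\mathfrak C_N$ with the following property. Let $a_N=\mathfrak C_N+a$ and let $(F_N)$ be admissible. Then there are processes $\chi,f,Y$ with values in $\Pi_N\mathcal P_q$, for some fixed $q$, and a deterministic function $\bar b$, such that $\chi(0)=F_N$ and*
$$(\partial_t+L)\chi+\mathcal N(\chi)-a_N\chi=\sqrt2\,\Pi_N\xi+f+\bar bY.\tag{2.2}$$
*Put $b=3\mathfrak c(\chi,\chi)-a_N$. For every $\alpha<s$, uniformly on $(0,T]$,*
$$\|\chi\|_{\mathcal A^\alpha}+\|f\|_{\mathcal B^{-\beta}}+\|Y\|_{\mathcal B^\beta}+\zeta^{-1}(|b|+|\bar b|)\lesssim1.\tag{2.3}$$
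*In the same norms, the objects with cut-offs $N$ and $N'\ge N$ differ by $O(N^{-\epsilon})$. Moreover:*

*(a) $\chi$ converges almost surely in $C([0,T],H^{-\gamma})$.*

*(b) If $F_N=X_N(0)$, then $\|\chi_m(t)\|_{L^2(\Omega)}\lesssim\langle m\rangle^{-s}$.*

*(c) If $\mathcal N^\diamond(X_N)$ is bounded in $\mathcal B^{-\beta}$, then $\mathfrak C_N-3\mathfrak c(X_N,X_N)$ is bounded.*

### 2.2 $L^2$ a priori estimates and coming down from infinity

Write $\mathcal H=\mathcal H[\chi,\chi]$. By (2.2), $\phi=\chi+v$ solves (1.6) if and only if $\partial_tv=-\mathcal D(v)$, where
$$\mathcal D(v)=Lv+\mathcal N(v)+3\mathcal N(\chi,v,v)+3\mathcal Hv+bv+f+\bar bY.\tag{2.4}$$
For a large constant $C$, set
$$\mathcal E(v)=\|v\|_{H^s}^2+\|v\|_M^4,\qquad\Xi=1+[\chi]+\|\mathcal H\|_{\rm op}+\|f\|_{H^{-\beta}},$$
$$h=C\Xi^C+C\zeta\|Y\|^2,\qquad\mathcal K=\int_0^Th\,\mathrm dt.$$
By Lemma 2.3 and (2.3), all moments of $\Xi(t)$ and $\mathcal K$ are bounded uniformly in $N$ and $t\le T$. The next argument follows the energy method of [CF23].

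**Proposition 2.5 (A priori estimate).** *Every solution $v$ is global, and for $0\le u<t\le T$,*
$$\|v(t)\|^2+\int_u^t\mathcal E(v)\lesssim\|v(u)\|^2+\mathcal K,\qquad\|v(t)\|^2\lesssim t^{-1-\frac1{2s}}+\mathcal K.\tag{2.5}$$

*Proof.* By (1.2), $(Lv+\mathcal N(v),v)\gtrsim\mathcal E(v)$. By (A.2) and (A.3),
$$|\mathcal T(\chi,v,v,v)|+|(\mathcal Hv,v)|+|(f,v)|\lesssim\Xi\,(1+\mathcal E(v))^{1-\epsilon}.$$
Young's inequality now gives
$$\partial_t\|v\|^2+\delta\mathcal E(v)\le h+C\zeta\|v\|^2.\tag{2.6}$$
Since $\zeta$ is deterministic and integrable, this yields global existence and the first bound.

Let $r=\frac{2s}{2s+1}$. By (A.3), the function $y(t)=e^{-C\int_0^t\zeta}\|v(t)\|^2$ satisfies $y'+\delta y^{1+r}\le h$. The function $(\delta rt)^{-1/r}+\int_0^th$ is a supersolution which is infinite at zero. Comparison gives the second bound. ∎

### 2.3 Removing the cut-off

For $\phi=\chi+v$, define
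$$Q(w)=3\mathcal T(\phi,\phi,w,w)-a_N\|w\|^2,\qquad k=C\zeta+C\Xi^C(1+\|v\|)^C(1+\|v\|_{H^s}).$$

**Lemma 2.6.** *For all $v,w\in H^s$ we have $|Q(w)|\le\frac14(Lw,w)+k\|w\|^2$ and*
$$(\mathcal D(v)-\mathcal D(v-w),w)\ge\tfrac12(Lw,w)-k\|w\|^2.\tag{2.7}$$

*Proof.* The left side of (2.7) equals $(Lw,w)+Q(w)-3\mathcal T(\phi,w,w,w)+4V(w)$, and
$$Q(w)=3(\mathcal Hw,w)+b\|w\|^2+6\mathcal T(\chi,v,w,w)+3\mathcal T(v,v,w,w).$$
By (A.1) and (A.2),
$$|Q(w)|\lesssim\Xi(1+\|v\|)\|w\|^2_{H^\beta}+(\zeta+\Xi\|v\|_{H^s}+\|v\|^2)\|w\|^2,$$
$$|\mathcal T(\phi,w,w,w)|\lesssim(\Xi+\|v\|)\|w\|_{H^\beta}\|w\|_M^2.$$
Absorb $\|w\|_M^2$ into $V(w)$ by Young's inequality. Then use $\|w\|_{H^\beta}\le\|w\|^{1-\beta/s}\|w\|_{H^s}^{\beta/s}$ and Young's inequality again. ∎

*Proof of Theorem 1.1.* (i) By Proposition 2.4, Lemma 2.3 and Borel–Cantelli, the sequences $\chi_N,\mathcal H_N,f_N,Y_N$ are almost surely Cauchy in every $L^p([0,T])$, $p<\infty$. The norms in space are $[\cdot]$, $\|\cdot\|_{\rm op}$, $H^{-\beta}$ and $L^2$ respectively. We work on this event, on which $\sup_N\mathcal K_N<\infty$.

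Suppose that $v_N(t_0)$ is bounded in $L^2$. On $[t_0,T]$, (2.5) bounds $v_N$ in $L^\infty L^2\cap L^2H^s$, hence in $L^{2s/\beta}H^\beta$, and it bounds $k_N$ in $L^1$. By (A.2), $\|\mathcal N(\chi,v,v)\|_{H^{-\beta}}\lesssim[\chi]\|v\|\|v\|_{H^\beta}$. It follows from (2.4) and Hölder's inequality that
$$\mathcal D_N(v_{N'})-\mathcal D_{N'}(v_{N'})\longrightarrow0\quad\text{in }L^2H^{-\beta}+L^1L^2,\qquad N,N'\to\infty.$$
Apply (2.7) for $\mathcal D_N$ to $w=v_N-v_{N'}$, and use Gronwall's lemma. Uniformly in $t_0\le u\le t\le T$, with a finite random constant,
$$\|w(t)\|^2+\int_u^t\|w\|^2_{H^s}\le C\|w(u)\|^2+o(1).\tag{2.8}$$
Taking $u=t_0=0$ shows that $v_N$ converges in $CL^2\cap L^2H^s$. Together with Proposition 2.4(a), this proves convergence of the solutions. The limit $v$ solves the limiting remainder equation, and by (2.7) it is the only solution in this class.

Letting $N'\to\infty$ in $\Pi_N(F_{N'}-F_N)$ gives $\|\Pi_NF-F_N\|_{\mathcal A^\alpha}\lesssim N^{-\epsilon}$. Hence the sequence that alternates between $F_N$ and $\Pi_NF$ is admissible. Apply the result just proved to it, with perturbations alternating between $z_N$ and $\Pi_Nz$, and repeat with the parities exchanged. This shows that $\phi_N^{F+z}$ has the same limit.

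(ii) The upper bound follows from (2.5), using the same shift for both solutions.

For optimality, start $v$ from $z=N^s\sum_{j=1}^Ne_{(j,\dots,j)}$. Each matrix entering $\|z\|_M$ has $N$ non-zero singular values, all equal to $N^s$. So $\|z\|^2=N^{2s+1}$ and $\mathcal E(z)\lesssim N^{2s}\|z\|^2$. For every $\delta>0$, Lemma A.1 and Young's inequality give
$$|(\mathcal D(v),z)|\le\delta\mathcal E(v)+C_\delta\big(\mathcal E(z)+h+\zeta\|v\|^2+\zeta\|z\|^2\big).$$
Integrate in time and use (2.5). Almost surely, for $t\le N^{-2s}$ and $N\to\infty$,
$$|(v(t)-z,z)|\le\big(C\delta+C_\delta tN^{2s}+o(1)\big)\|z\|^2.$$
Choose $\delta$ small, and then let $t$ be a small multiple of $N^{-2s}$. For large $N$ we get $\|v(t)\|\ge\frac12\|z\|\asymp t^{-1/2-1/4s}$, whereas the remainder started from $0$ stays bounded. ∎

## 3 The invariant measure

Here we take the shift with $F_N=X_N(0)$. By (2.5), uniformly in $N$ and in the initial condition of $\phi$,
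$$\sup_{[1,2]}\|v\|+\int_1^2\big(\mathcal E(v)+k\big)\quad\text{has bounded moments of all orders.}\tag{3.1}$$

### 3.1 Mixing and convergence

*Proof of Theorem 1.2(i).* We use a coupling by change of measure, as in [ATW06]. Let $\tilde\phi=\phi_N^y$ on $[0,1]$, and write $w=\phi^x_N-\tilde\phi$. On $[1,2]$, let $\tilde\phi$ solve (1.6) with the extra drift $\Lambda w/\|w\|$ until $w$ vanishes, and let $\tilde\phi=\phi_N^x$ afterwards. Before that time, (2.7) gives
$$\partial_t\|w\|\le k\|w\|-\Lambda.$$
Here $k$ is computed from $\phi_N^x$, so it does not depend on $\Lambda$.

By (3.1) there is $R$, independent of $N,x,y$, such that the event $\{\|w(1)\|\le R,\ \int_1^2k\le R\}$ has probability at least $\frac12$. With $\Lambda=Re^R$, we have $w(2)=0$ on this event.

The extra drift is adapted and bounded by $\Lambda$ in $L^2$. Girsanov's theorem gives a density $\mathcal Z$ with $\mathbb E\mathcal Z^{-1}\le e^{\Lambda^2/2}$, such that $\tilde\phi(2)$ has the law of $\phi_N^y(2)$ under $\mathcal Z\mathbb P$. Put $\epsilon=\frac14e^{-\Lambda^2/2}$. The event $E=\{w(2)=0,\ \mathcal Z\ge\epsilon\}$ has probability at least $\frac14$, and the laws of $\phi_N^x(2)$ and $\phi_N^y(2)$ both dominate $\epsilon\,\mathbb P(\phi_N^x(2)\in\cdot\,,E)$. Their total variation distance is therefore at most $1-\epsilon/4$. Iterating, and using the invariance of $\nu_N$, gives (1.7). ∎

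For each $t$, the law of $\phi_N^0(t)$ converges by Theorem 1.1. By (1.7), $(\nu_N)$ is then Cauchy in the Prokhorov metric, and we call its limit $\nu$. Total variation is weakly lower semicontinuous, so (1.7) passes to the limit for every $x\in\mathcal S$.

*Proof of Theorem 1.2(iii).* The set $\mathcal S$ is Borel by Fubini's theorem. Theorem 1.1 with $F_N=0$ gives $L^2\subset\mathcal S$. With $F_N=X_N(0)$, which is independent of the noise at positive times, it gives $\mathfrak g(\mathcal S)=1$.

Let $x\in\mathcal S$ and $t>0$. Almost surely, $v_N=\phi_N^x-\chi_N$ converges in $C([0,t],H^{-\gamma})$. By (2.5) it is bounded in $L^\infty L^2\cap L^2H^s$ on $[t/2,t]$, so it converges in $L^2([t/2,t],L^2)$. Averaging (2.8) over $u\in[t/2,t]$ shows that $v_N(t)$ converges in $L^2$.

The sequence $\chi_N(t)$ is admissible. By Theorem 1.1(i), applied at initial time $t$, the solutions restarted from $\Pi_N\phi^x(t)$ therefore converge almost surely to $\phi^x(t+\cdot)$. Since $\phi^x(t)$ is independent of the later noise, we get both $\phi^x(t)\in\mathcal S$ almost surely and the Markov property. The remaining claims follow from the limiting form of (1.7). ∎

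### 3.2 Tails and non-Gaussianity

Start (1.6) from $\nu_N$, independently of $\xi$. By (3.1) there is a deterministic $t_N\in[1,2]$ with $\mathbb E\|v(t_N)\|^2_{H^s}\lesssim1$. Evaluating at this time realizes $\nu_N$ as the law of $\phi=\chi+v$. All moments of $\|v\|$ and $\Xi$ are bounded, and $k$ is bounded in $L^{3/2}(\Omega)$.

Let $S=\frac12(\phi,L\phi)+V(\phi)-\frac{a_N}2\|\phi\|^2$. For a polynomial vector field $u$ on $\Pi_NL^2$, two integrations by parts and Lemma 2.6 give
$$\begin{aligned}\mathbb E_{\nu_N}\big|(u,\nabla S)-\operatorname{div}u\big|^2&=\mathbb E\big[(Lu,u)+Q(u)+\operatorname{Tr}((\nabla u)^2)\big]\\&\le\mathbb E\big[2(Lu,u)+k\|u\|^2+\operatorname{Tr}((\nabla u)^2)\big].\end{aligned}\tag{3.2}$$

*End of the proof of Theorem 1.2(ii).* We tilt the measure, following [HS21]. By (A.4), for small $\epsilon$ the probability measure $\tilde\nu_N\propto\exp(\epsilon\|\phi\|^4_{H^{-\gamma}})\nu_N$ exists. Its Langevin dynamic adds to the right side of (2.6) at most
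$$8\epsilon\|\chi+v\|^3_{H^{-\gamma}}\|v\|_{H^{-\gamma}}\lesssim\epsilon\big(\mathcal E(v)+\|\chi\|^4_{H^{-\gamma}}\big).$$
For $\epsilon$ small, independently of $N$, (2.5) thus holds for the tilted dynamic, with $\|\chi\|_{H^{-\gamma}}^4$ added to $h$. Hence $\tilde\nu_N(\|\phi\|_{H^{-\gamma}}\le R)\ge\frac12$ for a fixed $R$. This implies $\mathbb E_{\nu_N}\exp(\epsilon\|\phi\|^4_{H^{-\gamma}})\le2e^{\epsilon R^4}$, and the bound passes to $\nu$.

Taking $u=e_0$ in (3.2) gives $\mathbb E_{\nu_N}(\partial_{\phi_0}S)^2\lesssim1$. Since $\mathbb E_{\nu_N}[\phi_0\,\partial_{\phi_0}S]=1$, we obtain $\mathbb E_{\nu_N}\phi_0^2\gtrsim1$. By uniform integrability the same holds under $\nu$. So under $\nu$ the variable $\phi_0$ is centred and non-constant, and $\mathbb E_\nu e^{\epsilon\phi_0^4}<\infty$. It cannot be Gaussian. ∎

### 3.3 Comparison with the free field

*Proof of Theorem 1.3.* For $|m|_\infty\le K$, Wick's rule shows that the first chaos component of $\mathcal N^\diamond(X_K)_m$ is $\Sigma_K(m)(X_K)_m$, where
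$$\Sigma_K(m)=3\sum_\pi\lambda_\pi\sum_{x\in\mathbb Z^{I_1},\,|x|_\infty\le K}\Big(\frac1{L(x,m_{I_1^c})}-\frac1{L(x,0)}\Big).$$
The summand is $O\big(\langle x\rangle^{-2s}\min(1,\langle m\rangle/\langle x\rangle)^\theta\big)$, and $2s+\theta>d-1$. So $\Sigma_K$ has a pointwise limit $\Sigma$. Uniformly in $K$, the term indexed by $\pi$ is
$$O\big(\langle m\rangle^{(|I_1|-2s)_+}\log(2\langle m\rangle)\big).\tag{3.3}$$

*The case $8s>3d-2$.* Here $8\beta>3d-2$, and in particular $4\beta>d$. Put $w_m=\langle m\rangle^{-2\beta}$. Estimating the first and third chaos separately gives
$$\|\mathcal N^\diamond(X_N)\|^2_{\mathcal B^{-\beta}}\lesssim\sum_{|m|_\infty\le N}\langle m\rangle^{-4\beta}\Sigma_N(m)^2+\sum_\pi\mathcal T_\pi(w,w,w,w)\lesssim1,$$
by (3.3) and $\mathcal T_\pi(w,w,w,w)\le\|w\|^4$. By Proposition 2.4(c), (2.2) and (2.3) then hold with $\chi=X_N$, $\bar b=0$, $Y=0$ and $f=\mathcal N^\diamond(X_N)+bX_N$. Realize $\nu_N$ with this shift as in Section 3.2. By (2.4),
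$$\|\mathcal N(\phi)-a_N\phi\|_{H^{-\beta}}\lesssim\Xi(1+\|v\|)^3(1+\|v\|_{H^\beta}).$$
By interpolation $\|v\|_{H^\beta}$ is bounded in $L^{2+\epsilon}(\Omega)$, so the right side is bounded in $L^2(\Omega)$. The Gaussian logarithmic Sobolev inequality [Gro75] gives
$$\operatorname{Ent}(\nu_N|\mathfrak g_N)\le\tfrac12\mathbb E_{\nu_N}\|L^{-1/2}(\mathcal N(\phi)-a_N\phi)\|^2\lesssim1.$$
Relative entropy is jointly lower semicontinuous, so $\operatorname{Ent}(\nu|\mathfrak g)<\infty$.

*The case $8s\le3d-2$.* As for local models [HKN24], we separate the measures using the renormalized nonlinearity. Let $B$ be a finitely supported multiplier with $\sum_mB_m^2\le1$. Below, $C$ does not depend on $B$, and $K\le N$ are large enough that $B=\Pi_KB$. Put
$$U_{B,K,c}(\phi)=\big(B\phi,L\phi+\mathcal N(\Pi_K\phi)-c\phi\big)-\operatorname{Tr}B.$$
By Proposition 2.4(b), $B\chi$ is bounded in $\mathcal B^s$. So (3.2) with $u=B\phi$ gives $\mathbb E_{\nu_N}U_{B,N,a_N}^2\le C$. Next,
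$$\mathcal N(\phi)-3\mathfrak c(\chi,\chi)\phi=\mathcal N^\diamond(\chi)+3\mathcal H[\chi,\chi]v+3\mathcal N(\chi,v,v)+\mathcal N(v).$$
Replace $(\chi,v)$ by $(\Pi_K\chi,\Pi_Kv)$ in this identity. By (2.3) with $\alpha>\beta$ and Lemmas 2.2, 2.3 and A.1, each fixed entry of the right side changes by $O(K^{-\epsilon})$ in $L^{3/2}(\Omega)$. With $c_{K,N}=3\mathfrak c(\Pi_K\chi,\Pi_K\chi)-b$, we obtain $\mathbb E_{\nu_N}|U_{B,K,c_{K,N}}|\le C+C_BK^{-\epsilon}$.

For fixed $K$ the numbers $c_{K,N}$ are bounded. A diagonal extraction in $N$ therefore gives constants $c_K$, independent of $B$, such that
$$\limsup_{K\to\infty}\mathbb E_\nu|U_{B,K,c_K}|\le C.\tag{3.4}$$

Now let $X=X_K(0)$ and $\mu_K=3\mathfrak c(X,X)-c_K$. Under $\mathfrak g$, the variable $U_{B,K,c_K}$ has the law of
$$(BX,LX)-\operatorname{Tr}B+(BX,\mathcal N^\diamond(X))+\mu_K(BX,X).$$
Its mean is $\sum_mB_m(\Sigma_K(m)+\mu_K)/L(m)$, and its variance is at most $C(1+\mu_K^2)$. The variance bound is immediate for the quadratic terms. For the quartic term it follows from the Poincaré inequality. Indeed, its Malliavin derivative has norm at most a constant times
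$$\|B\mathcal N^\diamond(X)\|_{H^{-\beta}}+\|BX\|_{H^\beta}\|D\mathcal N^\diamond(X)\|_{\mathcal L(\mathfrak H,H^{-\beta})},$$
which is bounded in $L^2(\Omega)$ by (2.1) and Lemma 2.3.

Suppose that $\mathfrak m=\nu\wedge\mathfrak g$ is not zero. For $B=\mathbf 1_{\{0\}}$, the variable $U_{B,K,c_K}-\mu_K\phi_0^2$ is bounded in $L^2(\mathfrak g)$. Since $\int\phi_0^2\,\mathrm d\mathfrak m>0$, (3.4) shows that $(\mu_K)$ is bounded. Let $\mu$ be a limit point. For general $B$, integrate the difference between $U_{B,K,c_K}$ and its $\mathfrak g$-mean against $\mathfrak m$. By (3.4) and the variance bound,
$$\Big|\sum_mB_m\frac{\Sigma(m)+\mu}{L(m)}\Big|\le C.$$
Hence $(\Sigma+\mu)/L\in\ell^2(\mathbb Z^d)$.

In the present case $d-1-2s>0$. Riemann sums for the terms with $|I_1|=d-1$, and (3.3) for the others, give
$$\Sigma(m)=-C_0\sum_c\lambda_{(\{c\},[d]\setminus\{c\},\emptyset)}|m_c|^{d-1-2s}+o(|m|^{d-1-2s}),$$
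where $C_0=6\int_{\mathbb R^{d-1}}\big(|x|_\theta^{-2s}-(1+|x|_\theta^\theta)^{-2s/\theta}\big)\mathrm dx>0$. By (1.2), $|\Sigma+\mu|/L\gtrsim|m|^{d-1-4s}$ for large $m$ in a cone around some coordinate axis. Square summability forces $8s>3d-2$, a contradiction. ∎

## 4 Estimates on random fields and operators

### 4.1 Random fields

*Proof of Lemma 2.2.* The bounds in $\mathcal B$ are immediate. For a multiplier $P$ with symbol $p$, we have $D(PF)=P\,DF$ and $\nabla_A(PF)=P\nabla_AF+[P,A]F$. So only the commutator needs an argument. Its non-zero entries are $(p(m)-p(m'))F_{m'}$ and $(p(m)-p(m'))F_m$, where $m_c=\ell$ and $\langle m\rangle\asymp\langle m'\rangle$. By (2.1), for any real $\sigma$,
$$\|[P,A]F\|^2_{\mathcal B^{\alpha+\sigma}}\lesssim\|F\|^2_{\mathcal A^\alpha}\sum_{m:\,m_c=\ell}\langle m\rangle^{2\sigma}|p(m)-p(m')|^2.$$
For $\Pi_K$ and $1-\Pi_K$, the sum vanishes unless $|\ell|\asymp K$. It then has $O(|\ell|^{2\omega})$ non-zero terms, each of order $K^{2\sigma}$, as required.

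For $P_t$, the mean value theorem and $\theta\ge\omega$ give $|L(m)-L(m')|\lesssim(|\ell|/\langle m\rangle)^\omega L(m)$. Thus
$$|e^{-tL(m)}-e^{-tL(m')}|\lesssim e^{-t/2}\Big(\frac{|\ell|}{\langle m\rangle}\Big)^\omega t\langle m\rangle^{2s}e^{-\delta t\langle m\rangle^{2s}}.\tag{4.1}$$
A hyperplane contains $O(\rho^{2\omega})$ points with $\langle m\rangle\asymp\rho$. So the sum is at most a constant times
$$e^{-t}|\ell|^{2\omega}\sum_\rho\rho^{2\sigma}(t\rho^{2s})^2e^{-\delta t\rho^{2s}}\lesssim e^{-t}|\ell|^{2\omega}t^{-\sigma/s}.$$

Finally, $DX_N(DX_N)^*=\Pi_NL^{-1}$ and $\nabla_AX_N=\sqrt2\int_{-\infty}^t[P_{t-u}\Pi_N,A]\xi(\mathrm du)$. By (4.1), the entries of $\nabla_AX_N$ at $m$ and $m'$ have variance $O((|\ell|/\langle m\rangle)^{2\omega}\langle m\rangle^{-2s})$. This remains true when the cut-off separates $m$ from $m'$, because then $\langle m\rangle\asymp|\ell|$. Summing over dyadic shells bounds $X_N$ in $\mathcal A^\alpha$ for every $\alpha<s$. Admissibility follows from $X_{N'}-X_N=(1-\Pi_N)X_{N'}$. ∎

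### 4.2 Reduction to one Gaussian estimate

We use two classical inequalities, valid for $1\le p<\infty$. The first is the Maurey–Pisier inequality [Pis86, Theorem 2.2]. Let $W$ be a Gaussian polynomial with values in a finite-dimensional normed space, and let $\xi'$ be an independent copy of $\xi$. Then
$$\|W-\mathbb EW\|_{L^p}\le\tfrac\pi2\|\xi'(DW)\|_{L^p}.\tag{4.2}$$
The second is the non-commutative Khintchine inequality (see [Tro15, Theorem 4.1.1]). For matrices $M_i$ with at most $n$ rows and columns, and independent standard Gaussians $g_i$, it states in operator norm that
$$\Big\|\sum g_iM_i\Big\|_{L^p}\le C_p\sqrt{\log2n}\,\max\Big(\Big\|\sum M_iM_i^*\Big\|,\Big\|\sum M_i^*M_i\Big\|\Big)^{1/2}.\tag{4.3}$$
The two terms in the maximum correspond to adjoining $i$ to the column index or to the row index.

Let $F,G\in\mathcal P_q$ have $\mathcal A^\beta$ norm at most one. On a cube containing their supports, let $Z,Z'$ be arrays of independent centred Gaussians of variance $\langle m\rangle^{-2\beta}$, independent of each other and of $\xi$.

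**Lemma 4.1.** *For every seminorm $|\cdot|$ and every bilinear map $\Phi$ into a normed space,*
$$\big\||F|\big\|_{L^p}\lesssim\big\||Z|\big\|_{L^p},\qquad\|\Phi(F,G)-\mathbb E\Phi(F,G)\|_{L^p}\lesssim\|\Phi(Z,Z')\|_{L^{2p}}.$$

*Proof.* Let $\Lambda=\|DF\|_{\mathcal L(\mathfrak H,H^\beta)}$. Given $\xi$, the array $\xi'(DF)$ is a centred Gaussian whose covariance is dominated by that of $\Lambda Z$. Adding an independent Gaussian and applying Jensen's inequality gives
$$\mathbb E_{\xi'}|\xi'(DF)|^p\le\Lambda^p\,\mathbb E_Z|Z|^p,$$
even if the seminorm depends on $\xi$. With (4.2), this proves the first bound.

For the second, apply (4.2) and the Leibniz rule. By the last display and Hölder's inequality,
$$\|\Phi(\xi'(DF),G)\|_{L^p}\lesssim\big\||G|_*\big\|_{L^{2p}},\qquad|G|_*=\big(\mathbb E_Z\|\Phi(Z,G)\|^p\big)^{1/p}.$$
Now apply the first bound to the seminorm $|\cdot|_*$. The term containing $DG$ is treated in the same way. ∎

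**Lemma 4.2.** *All moments of $[Z]$ and $\|\mathcal N(Z,Z',\cdot)\|_{\rm op}$ are bounded uniformly in the cube.*

*Proof.* The matrices defining $[\Delta_\rho Z]$ have $O(\rho^{2\omega})$ rows and columns, and independent entries of standard deviation $O(\rho^{-2\beta})$. By (4.3), their norms are $O(\rho^{\omega-2\beta}\sqrt{\log2\rho})$ in $L^p$. This is summable by (1.8).

For the second claim, fix $\pi$ and $\alpha\in(\frac{d-1}4,\beta)$. Consider the tensor with non-negative entries
$$t^\alpha(m_1,m_2,m_3,m_4)=\mathcal T_\pi(e_{m_1},e_{m_2},e_{m_3},e_{m_4})\prod_i\langle m_i\rangle^{-\alpha}.$$
We must bound the norm of the matrix $\sum g_{m_1}g'_{m_2}t^\beta(m_1,m_2,\cdot,\cdot)$. The part of $t^\beta$ on which $\max_i\langle m_i\rangle\asymp\rho$ has dimensions polynomial in $\rho$, and it is bounded entrywise by $C\rho^{\alpha-\beta}t^\alpha$. Two applications of (4.3) bound its contribution by $C\rho^{\alpha-\beta}\log2\rho$ times the largest norm of $t^\alpha$ viewed as a matrix, with its four indices split as $2+2$ or $1+3$. It remains to show that these norms are finite. Up to permuting the blocks there are two cases, which we describe in the variables of (1.1).

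For the split $(m_1,m_2\,|\,m_3,m_4)$, the matrix is block diagonal, with rank one blocks indexed by $(y,z,y',z')$. Each block has norm at most $\sum_{x\in\mathbb Z^{I_1}}\langle x\rangle^{-4\alpha}$. This is finite because $|I_1|\le d-1<4\alpha$.

For the split $(m_1\,|\,m_2,m_3,m_4)$, the rows have disjoint supports. So the squared norm is at most
$$\sum_{x',y',z'}\langle(y',z')\rangle^{-2\alpha}\langle(x',z')\rangle^{-2\alpha}\langle(x',y')\rangle^{-2\alpha}.$$
Suppose the largest of the three variables has size $\rho$ and belongs to the block $I$, and the second largest has size $\rho'\le\rho$. These terms contribute $O(\rho^{|I|-4\alpha}(\rho')^{d-|I|-2\alpha})$. The sum over $\rho'\le\rho$ converges, since $|I|<4\alpha$ and $d<6\alpha$. ∎

### 4.3 The Ward identity

**Lemma 4.3.** *Let $F,G\in\mathcal P_q$ with $\|G\|_{\mathcal A^\beta}\le1$. For $I\subsetneq[d]$ and every integer $K\ge1$,*
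$$|\tau^I_{F,G}(n)-\tau^I_{F,G}(0)|\lesssim\langle n\rangle^\omega\|F\|_{\mathcal A^\beta},\qquad|\mathfrak c(F,G)|\lesssim K^\omega\|F\|_{\mathcal A^\beta}+K^{-1/2}\|F\|_{\mathcal B^\beta}.$$

*Proof.* Let $c\notin I$, $n_c=\ell\ne0$, $A=A_{c,\ell}$ and $m=(x,n)$, so that $m'=(x,n')$. The law of $e^{uA}\xi$ does not depend on $u$. Differentiating $\mathbb E[F_mG_{m'}]$ along this rotation gives
$$\mathbb E[F_mG_m]-\mathbb E[F_{m'}G_{m'}]=\mathbb E\big[(\nabla_AF)_mG_{m'}+F_m(\nabla_AG)_{m'}\big].$$
Sum over $x\in\mathbb Z^I$, and use Cauchy–Schwarz, (2.1) and $\sum_x\langle x\rangle^{-4\beta}<\infty$. This gives $|\tau^I_{F,G}(n)-\tau^I_{F,G}(n')|\lesssim|\ell|^\omega\|F\|_{\mathcal A^\beta}$. Halving each coordinate of $n$ until it vanishes produces a geometric series, which proves the first bound.

Now fix $c\notin I$. For some $\ell\in\{1,\dots,K\}$, the restriction of $F$ to $\{m_c=\ell\}$ has $\mathcal B^\beta$ norm at most $K^{-1/2}\|F\|_{\mathcal B^\beta}$. Let $n$ have $c$-th coordinate $\ell$ and all other coordinates zero. Cauchy–Schwarz and (2.1) give $|\tau^I_{F,G}(n)|\lesssim K^{-1/2}\|F\|_{\mathcal B^\beta}$. Combined with the first bound, this proves the second. ∎

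*Proof of Lemma 2.3.* Lemmas 4.1 and 4.2 bound $[F]$ and $\mathcal H[F,G]-\mathbb E\mathcal H[F,G]$. Since distinct entries are uncorrelated, (1.1) shows that $\mathbb E\mathcal H[F,G]$ is the multiplier with symbol
$$\sum_\pi\lambda_\pi\big(\tau^{I_1}_{F,G}(m_{I_1^c})-\tau^{I_1}_{F,G}(0)\big).$$
This is $O(\langle m\rangle^\omega)$ by Lemma 4.3, and $\omega<2\beta$. The Hessian bound follows.

The form $\mathcal T$ is invariant under orthogonal maps acting on a single index. Hence $\mathcal N^\diamond(F,G,G')\in\mathcal P_{3q}$, and both $\partial=D$ and $\partial=\nabla_A$ satisfy
$$\partial\mathcal N^\diamond(F,G,G')=\mathcal H[G,G']\partial F+\mathcal H[F,G']\partial G+\mathcal H[F,G]\partial G'.$$
The Hessian bound and Hölder's inequality complete the proof. ∎

## 5 Estimates on larger objects

### 5.1 Interpolation norms

By Lemma 2.3, the Picard iterates stay bounded in $\mathcal A^\beta$. The energy estimate needs their increments to lie in $\mathcal B^\beta$. To pass from one norm to the other, we set, for $\kappa\ge0$,
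$$J^\alpha_K(F)=\|F\|_{\mathcal A^\alpha}+K^{-d/2}\|F\|_{\mathcal B^\alpha},\qquad\|F\|_{\alpha,\kappa}=\inf\sum_KK^\kappa J_K^\alpha(F_K).$$
The infimum runs over finite decompositions $F=\sum_KF_K$ in $\mathcal P_q$, with $K$ dyadic. The norm can only decrease with $q$, and each trilinear operation replaces $q$ by $3q$. As we iterate finitely many times, we leave $q$ implicit.

These norms increase with $\alpha$ and $\kappa$. Moreover, $\|F\|_{\alpha,0}=\|F\|_{\mathcal A^\alpha}$, as one sees by letting $K\to\infty$, and $\|F\|_{\mathcal B^\alpha}\le\|F\|_{\alpha,d/2}$. By (2.1),
$$\|\Delta_\rho F\|_{\alpha,\kappa}\le\rho^\kappa J^\alpha_\rho(\Delta_\rho F)\lesssim\rho^\kappa\|\Delta_\rho F\|_{\mathcal A^\alpha}.\tag{5.1}$$

**Lemma 5.1.** *For $\sigma,\sigma'\ge0$,*
$$\|P_tF\|_{\alpha+\sigma,\kappa+\sigma'}\lesssim e^{-t/2}t^{-(\sigma+\sigma')/2s}\|F\|_{\alpha,\kappa}.$$

*Proof.* The case $\sigma'=0$ is Lemma 2.2. By the semigroup property we may therefore assume $\sigma=0<\sigma'$. It suffices to prove the bound with $K^\kappa J_K^\alpha(F)$ on the right, for each $K$. Lemma 2.2 gives
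$$K^{\kappa+\sigma'}J^\alpha_K\big((1-\Pi_K)P_tF\big)\lesssim e^{-t/2}t^{-\sigma'/2s}K^\kappa J^\alpha_K(F).$$
For the low frequencies, (5.1) and Lemma 2.2 give
$$\sum_{\rho\le K}\|\Delta_\rho P_tF\|_{\alpha,\kappa+\sigma'}\lesssim e^{-t/2}K^\kappa\|F\|_{\mathcal A^\alpha}\sum_\rho\rho^{\sigma'}\min\big(1,(\rho t^{1/2s})^{-2\sigma'}\big).$$
The last sum is $O(t^{-\sigma'/2s})$. ∎

The next lemma shows that new counterterms should be subtracted while $\kappa\le\omega$, and are no longer needed once $\kappa\geq\omega$.

**Lemma 5.2.** *Let $\|G\|_{\mathcal A^\beta},\|G'\|_{\mathcal A^\beta}\le1$. Then $|\mathfrak c(F,G)|\lesssim\|F\|_{\beta,\omega}$, and*
$$\|\mathcal N^\diamond(F,G,G')\|_{-\beta,\kappa}\lesssim\|F\|_{\beta,\kappa}\quad(\kappa\le\omega),\qquad\|\mathcal H[G,G']F\|_{-\beta,\kappa}\lesssim\|F\|_{\beta,\kappa}\quad(\kappa\ge\omega).$$

*Proof.* Again fix $K$, and let $J=J_K^\beta(F)$. Since $\omega+\frac12=\frac d2$, Lemma 4.3 reads $|\mathfrak c(F,G)|\lesssim K^\omega J$. This proves the first claim.

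Put $W=\mathfrak c(F,G)G'+\mathfrak c(F,G')G$, so that $\|W\|_{\mathcal A^\beta}\lesssim K^\omega J$. Consider
$$R=\mathcal N^\diamond(F,G,G')+(1-\Pi_K)W=\mathcal H[G,G']F-\Pi_KW.$$
The first expression and Lemmas 2.2 and 2.3 give $\|R\|_{\mathcal A^{-\beta}}\lesssim J+K^{\omega-2\beta}J\lesssim J$. For the second expression, use Lemma 2.3, (2.1) and $\sum_{|m|_\infty\le K}\langle m\rangle^{-4\beta}\lesssim K$. This gives
$$\|R\|_{\mathcal B^{-\beta}}\lesssim\|F\|_{\mathcal B^\beta}+K^{1/2+\omega}J\lesssim K^{d/2}J.$$
Hence $\|R\|_{-\beta,\kappa}\lesssim K^\kappa J$ for every $\kappa$.

By (5.1), $\|\Delta_\rho W\|_{-\beta,\kappa}\lesssim\rho^{\kappa-2\beta}K^\omega J$. If $\kappa\le\omega$ and $\rho>K$, or if $\kappa\ge\omega$ and $\rho\le K$, this is at most a constant times $\rho^{\omega-2\beta}K^\kappa J$. Summing over $\rho$ proves the two remaining claims. ∎

### 5.2 Construction of the shift

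*Proof of Proposition 2.4.* Fix an integer $j_0$ such that $\eta=\omega/j_0<2s-2\beta$. We drop $N$ from the processes. For a symmetric trilinear map we use the identity
$$\mathcal N(\psi)-\mathcal N(\psi')=\sum\mathcal N(\psi-\psi',G,G'),\tag{5.2}$$
where $(G,G')$ runs over $(\psi,\psi)$, $(\psi,\psi')$ and $(\psi',\psi')$.

*Step 1: the counterterm.* Define stationary processes by $\psi^{-1}=0$ and
$$\psi^{j+1}(t)=X(t)-\int_{-\infty}^tP_{t-u}\mathcal N^\diamond(\psi^j(u))\,\mathrm du.$$
By Lemmas 2.2 and 2.3, each $\psi^j(t)$ is admissible. Since $2\beta+\eta<2s$, (5.2) and Lemmas 5.1 and 5.2 give by induction
$$\|\psi^j-\psi^{j-1}\|_{\beta,j\eta}\lesssim1,\qquad0\le j\le j_0.$$
Set $\psi=\psi^{j_0}$ and $\mathfrak C_N=3\mathfrak c(\psi,\psi)$, which does not depend on time. With $E=\mathcal N^\diamond(\psi^{j_0})-\mathcal N^\diamond(\psi^{j_0-1})$, we have
$$(\partial_t+L)\psi+\mathcal N(\psi)-\mathfrak C_N\psi=\sqrt2\,\Pi_N\xi+E,\qquad\|E\|_{-\beta,\omega}\lesssim1.$$

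If $\mathcal N^\diamond(X)$ is bounded in $\mathcal B^{-\beta}$, then taking $K=1$ bounds it in $\|\cdot\|_{-\beta,\omega}$. The same induction, run at $\kappa=\omega$, then bounds $\|\psi-X\|_{\beta,\omega}$. So $\mathfrak c(\psi-X,\psi+X)$ is bounded, which proves (c).

*Step 2: iteration with the counterterm frozen.* For $t\ge0$, let $\chi^0=\psi$, $b_j=3\mathfrak c(\chi^j,\chi^j)-a_N$, and
$$\chi^{j+1}(t)=X(t)+P_t(F_N-X(0))-\int_0^tP_{t-u}\big(\mathcal N^\diamond(\chi^j)+b_j\chi^j\big)\mathrm du.\tag{5.3}$$
The bracket equals $\mathcal N(\chi^j)-a_N\chi^j$. The increments $Y^j=\chi^{j+1}-\chi^j$ therefore satisfy
$$Y^0(t)=P_t(F_N-\psi(0))+\int_0^tP_{t-u}(a\psi-E)\,\mathrm du,\qquad Y^{j+1}(t)=-\int_0^tP_{t-u}S^j\,\mathrm du.$$
Here, with $(G,G')$ as in (5.2) for the pair $\chi^{j+1},\chi^j$, and with $\bar b_j=\sum\mathfrak c(G,G')-a_N$,
$$S^j=\sum\mathcal H[G,G']Y^j+\bar b_jY^j\tag{5.4}$$
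$$\phantom{S^j}=\sum\mathcal N^\diamond(Y^j,G,G')+\bar b_jY^j+\sum\big(\mathfrak c(Y^j,G)G'+\mathfrak c(Y^j,G')G\big).\tag{5.5}$$
We claim that for $t\in(0,T]$,
$$\|Y^j(t)\|_{\beta,\kappa}\lesssim t^{-(\kappa-j\eta)_+/2s},\qquad0\le\kappa\le\max(\omega,j\eta).\tag{5.6}$$
For $j=0$ this follows from Lemma 5.1.

Assume the claim up to $j$. Then each $G\in\{\chi^0,\dots,\chi^{j+1}\}$ is bounded in $\mathcal A^\beta$ and satisfies $\|G-\psi\|_{\beta,\omega}\lesssim\zeta$. Since
$$\mathfrak c(G,G')-\mathfrak c(\psi,\psi)=\mathfrak c(G-\psi,G')+\mathfrak c(G'-\psi,\psi),\tag{5.7}$$
Lemma 5.2 gives $|\bar b_j|+|b_{j+1}|\lesssim\zeta$. By monotonicity in $\kappa$, it suffices to prove the claim for $Y^{j+1}$ when $\kappa\ge(j+1)\eta$.

If $j<j_0$, then $\kappa\le\omega$. Apply Lemmas 5.1 and 5.2 to the three terms of (5.5). This bounds $\|Y^{j+1}(t)\|_{\beta,\kappa}$ by a constant times
$$\int_0^t\Big[(t-u)^{-\frac{2\beta+\eta}{2s}}u^{-\frac{\kappa-(j+1)\eta}{2s}}+(t-u)^{-\frac{\kappa-j\eta}{2s}}u^{-\frac\omega{2s}}+(t-u)^{-\frac\kappa{2s}}u^{-\frac{\omega-j\eta}{2s}}\Big]\mathrm du.$$
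All singularities are integrable, and $\omega+\eta<2\beta+\eta<2s$. So the integral is $O(t^{-(\kappa-(j+1)\eta)/2s})$.

If $j\ge j_0$, use (5.4) instead. Lemma 5.1 lets us put the gain $\eta$ on either index, so
$$\|Y^{j+1}(t)\|_{\beta,(j+1)\eta}+\|Y^{j+1}(t)\|_{\beta+\eta,j\eta}\lesssim\int_0^t\Big[(t-u)^{-\frac{2\beta+\eta}{2s}}+(t-u)^{-\frac\eta{2s}}\zeta(u)\Big]\mathrm du\lesssim1.\tag{5.8}$$
This proves (5.6).

Choose $i$ with $(i-1)\eta\ge d/2$. By (5.8), $Y^i$ is bounded in $\mathcal B^{\beta+\eta}$. Set $\chi=\chi^{i+1}$, $Y=Y^i$, $\bar b=\bar b_i$ and $f=\sum\mathcal H[G,G']Y^i$. Then (2.2) follows from (5.3) and (5.4). The bounds (2.3) on $Y$, $b$ and $\bar b$ have been proved, and the bound on $f$ follows from Lemma 2.3.

*Step 3: convergence.* We show by induction that every $\chi^j(t)$ is admissible, uniformly in $t\le T$. Assume this for $\chi^0,\dots,\chi^j$, and let $G,G'$ be two of these processes. By Lemmas 2.2 and 5.2,
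$$|\mathfrak c(G-\psi,(1-\Pi_K)G')|\lesssim\zeta K^{-\epsilon}.$$
On the other hand, $\mathfrak c(G-\psi,\Pi_KG')$ is a sum of $O(K^d)$ covariances. By (2.1), each changes by $O(N^{-\epsilon})$ between the cut-offs $N$ and $N'$. Take $K$ to be a small power of $N$. Then (5.7), and hence $b_j$, changes by $O(\zeta N^{-\epsilon})$. By (5.3) and Lemmas 2.2 and 2.3, $\chi^{j+1}$ is admissible. This closes the induction, and also gives the rates for $b$ and $\bar b$.

By (2.1), $\|Y_N-Y_{N'}\|_{\mathcal B^\beta}\lesssim K^{d/2}N^{-\epsilon}+K^{-\eta}$ for every $K$. This gives the rate for $Y$, and Lemma 2.3 gives the rate for $f$.

For (a), consider (5.3) with $j=i$. The first two terms converge in $L^p(\Omega;C([0,T],H^{-\gamma}))$ at a polynomial rate, by (2.1) and the usual Kolmogorov estimate for $X$. By (2.1) again, $\mathcal N^\diamond(\chi^i)$ and $\chi^i$ converge at a polynomial rate in every $L^p(\Omega\times[0,T])$, with values in $H^{-\beta-d/2-\epsilon}$ and $H^{-\gamma}$ respectively. For small $\epsilon$ we have $\beta+\frac d2+\epsilon-\gamma<2s$ and $\zeta\in L^{1+\epsilon}$. Hölder's inequality in time and Borel–Cantelli now give (a).

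Finally, let $F_N=X(0)$. Then (5.3) and Lemma 2.2 give
$$\|\chi(t)-X(t)\|_{\mathcal A^s}\lesssim\int_0^t\Big[(t-u)^{-\frac{s+\beta}{2s}}+(t-u)^{-\frac{s-\beta}{2s}}\zeta(u)\Big]\mathrm du\lesssim1,$$
and (b) follows from (2.1). ∎

**Remark 5.3.** The rough initial data of [CF23] are $\psi^0(0)$ for $\mathrm T^4_3$ and $\psi^1(0)$ for $\mathrm T^4_4$. In the latter, $3\mathfrak c(X,X)$ is replaced by its melonic part. The difference of these constants converges at rate $1/N$, so the data are admissible.

The objects in Step 2 are polynomials in $a$, so the limits are unchanged if $a$ is replaced by a sequence tending to $a$. If $V$ is replaced by $\lambda V$, then $\mathfrak C_N$ is a polynomial in $\lambda$, and for $a=0$ the process $\chi^j$ agrees with the formal solution up to $O(\lambda^j)$. Thus $\mathfrak C_N$ makes every order of perturbation theory converge. By induction on the order, this property determines its coefficients up to convergent sequences. So $\mathfrak C_N$ is the usual perturbative mass counterterm, up to the free parameter $a$.

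## Appendix A Facts about the nonlinearity

These bounds adapt those of [CF23, Appendices B and C] to general invariants.

**Lemma A.1.** *Let $r=\frac{2s}{2s+1}$. There is $\epsilon>0$ such that*
$$|\mathcal T(f_1,f_2,f_3,f_4)|\lesssim\prod_i\|f_i\|_M\le\prod_i\|f_i\|,\tag{A.1}$$
$$|\mathcal T(\chi,f_1,f_2,f_3)|\lesssim[\chi]\sum_i\|f_i\|_{H^\beta}\prod_{j\ne i}\|f_j\|_M,\tag{A.2}$$
$$\|v\|^{2+2r}\lesssim\mathcal E(v),\qquad\|v\|_{H^\beta}\lesssim\mathcal E(v)^{1/2-\epsilon},\tag{A.3}$$
$$\|v\|_{H^{-\gamma}}\lesssim\|v\|_M.\tag{A.4}$$

*Proof.* View the $f_i$ as matrices with rows indexed by $\mathbb Z^{I_1}$. Cauchy–Schwarz in $(y,z,y',z')$ gives
$$|\mathcal T_\pi(f_1,f_2,f_3,f_4)|\le\|f_1^*f_2\|_{\rm HS}\|f_3^*f_4\|_{\rm HS}.$$
The same holds for the other two blocks, with the arguments paired accordingly. Choosing a non-empty block and applying Hölder's inequality for Schatten norms proves (A.1).

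For (A.2), write $\chi=\chi^{I_1}+\chi^{I_2}+\chi^{I_3}$. Estimate the term containing $\chi^I$ using the block $I$. By the definition of $[\chi]$, we have $\|(\chi^I)^*f\|_{\rm HS}\le[\chi]\|f\|_{H^\beta}$, and the other factor is bounded as before.

By (1.2), some singleton $\{c\}$ enters $\|\cdot\|_M$. View $v$ as a matrix with rows indexed by $m_c$, and let $\Gamma=vv^*$, so that $\|\Gamma\|_{\rm HS}\le\|v\|_M^2$. For $K\ge1$,
$$\|v\|^2=\sum_\ell\Gamma_{\ell\ell}\le(2K+1)^{1/2}\|v\|_M^2+K^{-2s}\|v\|^2_{H^s}.$$
If $\mathcal E(v)\ge1$, the choice $K=\mathcal E(v)^{1/(4s+1)}$ gives the first bound in (A.3). If $\mathcal E(v)<1$, that bound follows from $\|v\|^2\le\mathcal E(v)$. The second bound follows by interpolation between $L^2$ and $H^s$.

Finally, $\|v\|^2_{H^{-\gamma}}\le\sum_\ell\langle\ell\rangle^{-2\gamma}\Gamma_{\ell\ell}\lesssim\|\Gamma\|_{\rm HS}$, because $\gamma>\frac14$. ∎
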